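\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cof}{cof}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\newtheorem*{clai}{Claim}
\numberwithin{equation}{section}

\title[Harmonic functions on stationary hypersurfaces]{Harmonic functions on stationary varifolds of codimension one: continuity, Harnack inequalities, and Liouville theorems}
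\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stationary varifolds arise as weak limits of minimal submanifolds, and each one carries a Laplace operator. We prove that every harmonic function on a stationary integral $n$-varifold in $\RR^{n+1}$ is \emph{continuous}, whatever the singular set and the multiplicity may be. This is false in higher codimension. The main ingredient is a \emph{maximum principle for the extrinsic H\"older quotient}, valid precisely up to the exponent $1/n$. It gives a H\"older estimate for the Dirichlet problem in a ball that involves no bound on area, curvature, topology, or Morse index.

As applications, we extend two theorems of Bombieri--Giusti \cite{BG} beyond area-minimizing boundaries. A Harnack inequality holds on each stationary integral varifold of codimension one with connected support. Positive harmonic functions are constant if the varifold has Euclidean volume growth and a tangent cone at infinity of multiplicity one.
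\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The coordinate functions of a minimal submanifold of Euclidean space are harmonic, and much of the regularity theory of minimal surfaces rests on estimates for their Laplace operator. The most useful estimates are those that survive when the curvature blows up and the submanifolds converge to a singular limit. The standard example is the mean value inequality of Michael--Simon \cite{MS}, which shows that harmonic functions on any stationary integral varifold are locally bounded. This is the first half of De Giorgi--Nash--Moser theory. It is natural to ask about the second half: \emph{are harmonic functions on a stationary integral varifold continuous?}

In codimension two the answer is no. Two planes in $\RR^4$ may meet at a single point, and a harmonic function may equal a different constant on each. In codimension one, the following is known:
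\begin{enumerate}
\item Bombieri--Giusti \cite{BG} proved a scale-invariant Poincar\'e inequality on \emph{area-minimizing} boundaries. They deduced a Harnack inequality, and with it H\"older continuity and a Liouville theorem.
\item Ilmanen \cite{Ilmanen}, extending Simon \cite{Simon:strict}, proved that two stationary integral $n$-varifolds cannot meet in a nonempty set of zero $(n-2)$-dimensional measure. Wickramasekera \cite{Wick} improved $n-2$ to $n-1$. Thus the example above has no direct analog.
\item Neel \cite{Neel} coupled Brownian motions on minimal surfaces in $\RR^3$. He showed that bounded harmonic functions are constant on properly embedded minimal surfaces of \emph{bounded curvature}.
\end{enumerate}

To our knowledge, the question has remained open for general stationary integral varifolds of codimension one. The difficulty is that a scale-invariant Poincar\'e inequality is not available: two sheets can be extremely close while being joined only by very small necks. At a singular point with a multiple hyperplane as a tangent cone, this could a priori happen on infinitely many scales. Bounds for the size of the singular set (see \cite{BDD}) do not decide the matter, since that set can have dimension $n-1$.

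This paper does three things:
\begin{enumerate}
\item We prove a H\"older estimate, in the \emph{Euclidean} distance, for the Dirichlet problem on embedded minimal hypersurfaces. Its constant is absolute (Corollary \ref{coro:embedded}).
\item We extend the estimate to stationary integral varifolds of codimension one, and answer the question above affirmatively (Theorems \ref{theo:dirichlet} and \ref{theo:continuity}).
\item We derive a Harnack inequality and a Liouville theorem, in every dimension and with no minimizing or stability hypothesis (Theorems \ref{theo:harnack} and \ref{theo:liouville}).
\end{enumerate}

\subsection{Notation}

Throughout, $n \geq 2$. We write $B_r(x)$ for an open ball in $\RR^{n+1}$, $B_r \triangleq B_r(0)$, and $\omega_n$ for the volume of the unit $n$-ball. A linear hyperplane $P$ is identified with the orthogonal projection onto it, and $A : X \triangleq \tr (AX)$ for symmetric matrices.

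We always denote by $V$ a stationary integral $n$-varifold in an open set $U \subset \RR^{n+1}$; see \cite{Allard, Simon:GMT}. Its weight measure is $\mu$, its support is $\spt V \subset U$, and its approximate tangent plane at $x$ is $P(x)$. For $f \in C^\infty(U)$ we set
\[ \nabla^V f \triangleq P \nabla f, \qquad \Delta_V f \triangleq P : \nabla^2 f. \]
Stationarity, applied to the vector field $fX$, gives
\begin{equation} \label{eq:parts}
\int \nabla^V f \cdot X \, d\mu = - \int f \divg_P X \, d\mu, \qquad X \in C^\infty_c(U; \RR^{n+1}).
\end{equation}

We use the Sobolev space obtained by completing the smooth functions (cf.\ Menne \cite{Menne}).

\begin{defi}
A function $u \in L^2_{\loc}(\mu)$ belongs to $H^1_{\loc}(V)$ if, on each open $W \subset\subset U$, it is the $L^2(\mu)$ limit of functions $u_k \in C^\infty(U)$ for which $\nabla^V u_k$ is Cauchy in $L^2(\mu)$. The limit of these gradients is denoted $\nabla^V u$; by \eqref{eq:parts} it depends only on $u$. We call $u \in H^1_{\loc}(V)$ \emph{harmonic} if
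\[ \int \nabla^V u \cdot \nabla^V \psi \, d\mu = 0 \text{ for all } \psi \in C^\infty_c(U), \]
or equivalently, by \eqref{eq:parts}, if $\int u \, \Delta_V \psi \, d\mu = 0$ for all such $\psi$.
\end{defi}

Where $\spt V$ is a smooth embedded hypersurface, this is the classical notion. Two standard facts will be used without comment. First, a weak $L^2_{\loc}$ limit of functions in $H^1_{\loc}(V)$ whose gradients are bounded in $L^2_{\loc}$ lies in $H^1_{\loc}(V)$, and the gradients converge weakly (Mazur's lemma). Second, if $\Phi : \RR \to \RR$ is Lipschitz, then $\Phi(u) \in H^1_{\loc}(V)$ and $|\nabla^V \Phi(u)| \leq \Lip(\Phi) |\nabla^V u|$, with the usual chain rule when $\Phi$ is also $C^1$.

\subsection{Main results}

\subsubsection{H\"older estimates on embedded minimal hypersurfaces}

On a Euclidean domain, the H\"older quotient of a harmonic function obeys the maximum principle, as one sees by comparing the function with its translates. A minimal hypersurface has no translations, and its Ricci curvature has the wrong sign for Bochner's formula. The principle holds nonetheless, provided distances are measured in $\RR^{n+1}$ and the exponent is small enough.

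\begin{theo} \label{theo:max.principle}
Let $\Sigma^n \subset \RR^{n+1}$ be a compact embedded minimal hypersurface with boundary, possibly disconnected. Let $u \in C^0(\Sigma)$ be harmonic in the interior, and let $0 < \alpha \leq \frac 1n$. If
\[ |u(x) - u(y)| \leq L |x-y|^\alpha \]
for all $x \in \Sigma$, $y \in \partial \Sigma$, then the same inequality holds for all $x, y \in \Sigma$. The statement is false for each $\alpha \in (\frac 1n, 1)$.
\end{theo}

\begin{coro} \label{coro:embedded}
If, in addition, $\partial \Sigma \subset \partial B_1$ and $u|_{\partial \Sigma}$ is $1$-Lipschitz for the Euclidean distance, then
\[ |u(x) - u(y)| \leq 2 |x-y|^{1/n} \text{ for all } x, y \in \Sigma. \]
\end{coro}

Equivalently, the harmonic measures of $x$ and $y$ are within $2|x-y|^{1/n}$ of each other in the Kantorovich distance. This holds even if $x$ and $y$ lie on different components of $\Sigma$.

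\begin{rema}
The proof doubles the variables, following Ishii--Lions \cite{IL}; the probabilistic counterpart is the coupling method of Lindvall--Rogers \cite{LR}. The closest earlier work is that of Neel \cite{Neel}. He couples Brownian motions on minimal surfaces so that their distance is dominated by a time-changed two-dimensional Bessel process. This corresponds to $\log |x-y|$, that is, to $\alpha = 0$.

No positive exponent can be reached by comparing the two Laplacians with equal weights (Remark \ref{rema:equal.weights}). We instead use weights that depend on the two tangent planes. The freedom to normalize a nondivergence equation separately at each point is also what underlies the estimates of Cordes \cite{Cordes}.
\end{rema}

\subsubsection{Continuity on stationary varifolds}

Since Corollary \ref{coro:embedded} involves no geometric bounds, one may hope that it holds for singular hypersurfaces. We prove this without approximating the varifold by smooth minimal hypersurfaces.

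\begin{theo}[The Dirichlet problem] \label{theo:dirichlet}
Suppose that $\overline{B}_\rho \subset U$ and that $\varphi : \partial B_\rho \to \RR$ is Lipschitz. There is $h \in C^0(\overline{B}_\rho)$ that is harmonic on $V$ in $B_\rho$, equals $\varphi$ on $\partial B_\rho$, and satisfies
\begin{equation} \label{eq:holder}
|h(x) - h(y)| \leq 2 \Lip(\varphi) \, \rho^{1 - 1/n} |x-y|^{1/n} \text{ for all } x, y \in \overline{B}_\rho.
\end{equation}
\end{theo}

From this we obtain the main result of the paper.

\begin{theo}[Continuity of harmonic functions] \label{theo:continuity}
Every harmonic function $u$ on a stationary integral $n$-varifold $V$ in $U \subset \RR^{n+1}$ agrees $\mu$-a.e.\ with a continuous function on $\spt V$. If $B_1 \subset U$, then
\begin{equation} \label{eq:interior}
|u(x) - u(y)| \leq C(n) \int_{B_1} |u - \varphi| \, d\mu + 2 \Lip(\varphi) \, |x-y|^{1/n}
\end{equation}
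for all $x, y \in \spt V \cap B_{1/2}$ and all Lipschitz $\varphi : B_1 \to \RR$.
\end{theo}

From now on, harmonic functions are identified with their continuous representatives. If $u$ is Lipschitz on $\spt V \cap \partial B_\rho$, then it satisfies \eqref{eq:holder} on $\spt V \cap \overline{B}_\rho$ (Corollary \ref{coro:comparison}). In particular, harmonic functions are $C^{0,1/n}$ across isolated singularities of any multiplicity.

\begin{exam} \label{exam:sharp}
The hypotheses and the form of the estimate are explained by three examples.
\begin{enumerate}
\item Codimension one is needed, as the two planes in $\RR^4$ show.
\item Stationarity cannot be relaxed to bounded mean curvature. On two tangent spheres, the indicator function of one sphere is harmonic, because a point has zero capacity.
\item No modulus of continuity depends only on $\sup |u|$ and $\mu(B_1)$. Take two nearby parallel hyperplanes, and let $u$ be $0$ on one and $1$ on the other.
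\end{enumerate}
\end{exam}

\begin{rema}
We do not prove that an arbitrary harmonic function on $V$ is locally H\"older continuous. We also do not know whether $1/n$ is the best exponent in \eqref{eq:holder}, although it is the best exponent in Theorem \ref{theo:max.principle}.
\end{rema}

\subsubsection{The Harnack inequality}

By Theorem \ref{theo:continuity}, a Sobolev function with zero gradient is constant when $\spt V$ is connected. This fact is close in spirit to the strong maximum principles of \cite{Ilmanen, Wick}, which we do not use. It takes the place of the Poincar\'e inequality in the proof of the next result.

\begin{theo} \label{theo:harnack}
Suppose that $\spt V$ is connected and that $K \subset \spt V$ is compact. There is $C = C(V, K)$ such that every nonnegative harmonic function on $V$ satisfies
\[ \sup_K u \leq C \inf_K u. \]
\end{theo}

Unlike in \cite{BG}, the constant must depend on $V$. This is seen on catenoids whose necks shrink to a point.

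\subsubsection{Liouville theorems}

Suppose that $U = \RR^{n+1}$ and that $V$ has \emph{Euclidean volume growth}, meaning $\sup_R R^{-n} \mu(B_R) < \infty$. Then $V$ has tangent cones at infinity. In this setting, mean value inequalities lead to finite dimensionality of spaces of harmonic functions of polynomial growth; see Colding--Minicozzi \cite{CM}. They do not force bounded harmonic functions to be constant.

\begin{theo} \label{theo:liouville}
Let $V$ be a stationary integral $n$-varifold in $\RR^{n+1}$ with Euclidean volume growth, and let $\bC$ be one of its tangent cones at infinity.
\begin{enumerate}
\item If $\bC$ has density one at some point, every bounded harmonic function on $V$ is constant.
\item If $\bC$ has density one almost everywhere, every nonnegative harmonic function on $V$ is constant.
\end{enumerate}
\end{theo}

Area-minimizing boundaries satisfy the hypothesis of (2). In general, $\bC$ may be unstable and may have junctions of dimension $n-1$ that disconnect its regular set. The density assumption cannot be dropped: for $n \geq 3$ the catenoid lies in a slab, so one of its coordinate functions is bounded. We make no claim about hypersurfaces of faster volume growth, such as those studied in \cite{MPR, Neel}.

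\subsection{Organization of the paper}

Section \ref{sec:two.point} contains an inequality for pairs of hyperplanes and the two-point maximum principle that follows from it. In Section \ref{sec:varifolds} we transfer the estimate to varifolds and prove Theorems \ref{theo:dirichlet} and \ref{theo:continuity}. Section \ref{sec:positive} treats positive harmonic functions and proves Theorem \ref{theo:harnack}. Theorem \ref{theo:liouville} is proved in Section \ref{sec:infinity}.

Appendix \ref{app:mean.value} recalls the mean value inequality. Appendix \ref{app:sharp} shows that the exponent in Theorem \ref{theo:max.principle} is sharp.

\section{From pairs of hyperplanes to H\"older estimates} \label{sec:two.point}

\subsection{An inequality for pairs of hyperplanes}

The Hessian of $z \mapsto |z|^\alpha$ at $z = re$, with $r > 0$ and $|e| = 1$, is $\alpha r^{\alpha - 2} S$, where
\[ S \triangleq I - (2-\alpha) \, e \otimes e. \]
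We regard $S$ also as a bilinear form, and write $S(v) \triangleq S(v,v)$.

\begin{lemm} \label{lemm:planes}
Let $0 < \alpha \leq \frac 1n$, and let $P$, $P'$ be linear hyperplanes in $\RR^{n+1}$. There are $s, t > 0$ and orthonormal bases $v_1, \ldots, v_n$ of $P$ and $w_1, \ldots, w_n$ of $P'$ such that
\begin{equation} \label{eq:planes}
\sum_{i=1}^n S(s v_i - t w_i) \leq 0.
\end{equation}
\end{lemm}

\begin{proof}
Set $\kappa \triangleq 2 - \alpha$ and $m \triangleq n-2$. Choose unit normals $\nu$, $\nu'$ to $P$, $P'$ so that
\[ a \triangleq \nu \cdot e = \cos \theta_1, \qquad b \triangleq \nu' \cdot e = \cos \theta_2, \qquad \theta_1, \theta_2 \in [0, \tfrac \pi 2]. \]
Let $\theta$ be the angle between $\nu$ and $\nu'$, and let $\theta_\pm \triangleq \theta_1 \pm \theta_2$. The triangle inequality on the sphere gives $|\theta_-| \leq \theta \leq \theta_+ \leq \pi - |\theta_-|$. Hence
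\begin{equation} \label{eq:angles}
\sin^2 \theta \geq \sin^2 \theta_-.
\end{equation}

Let $E$ be a three-dimensional subspace containing $e$, $\nu$, $\nu'$. Then $E^\perp \subset P \cap P'$ has dimension $m$. We let $v_i = w_i$, $i \geq 3$, be an orthonormal basis of $E^\perp$, on which $S$ is the identity.

For the next computation we restrict $S$ to $E$, where it has eigenvalues $1$, $1$, $\alpha - 1$. Its traces on the planes $P \cap E$ and $P' \cap E$ are
\[ T \triangleq \alpha + \kappa a^2, \qquad T' \triangleq \alpha + \kappa b^2. \]
By the singular value decomposition, we can choose orthonormal bases $v_1, v_2$ and $w_1, w_2$ of these planes so that $M \triangleq (S(v_i, w_j))_{i,j \leq 2}$ is diagonal with nonnegative entries. Then $N \triangleq \tr M$ satisfies $N^2 = |M|^2 + 2 |\det M|$. We have
\begin{align*}
|M|^2 & = \tr S^2 - |S\nu|^2 - |S\nu'|^2 + S(\nu, \nu')^2 \\
& = (1-\alpha)^2 + \alpha \kappa (a^2 + b^2) + (\cos \theta - \kappa ab)^2.
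\end{align*}
Since $\cof S = \kappa \, e \otimes e - (1-\alpha) I$, we also have
\[ |\det M| = |\nu \cdot (\cof S) \nu'| \geq \cos \theta \, \big( \kappa ab - (1-\alpha) \cos \theta \big). \]
When these are combined, the terms containing $ab \cos \theta$ cancel, and we find
\begin{equation} \label{eq:N.first}
N^2 \geq TT' + (1 - 2\alpha) \sin^2 \theta.
\end{equation}

\begin{clai}
With $\overline{T} \triangleq \frac 12 (T + T')$, we have
\begin{equation} \label{eq:N.second}
N \geq \overline{T} - \tfrac \alpha 2 \sin^2 \theta.
\end{equation}
\end{clai}
\begin{proof}[Proof of claim]
By \eqref{eq:N.first}, it is enough to show $D(\sin^2 \theta) \geq 0$, where
\begin{align*}
D(\sigma) & \triangleq TT' + (1-2\alpha) \sigma - \big( \overline{T} - \tfrac \alpha 2 \sigma \big)^2 \\
& = (1 - 2\alpha + \alpha \overline{T}) \sigma - \tfrac 14 \alpha^2 \sigma^2 - \tfrac 14 (T - T')^2.
\end{align*}
Since $\alpha \leq \frac 12$ and $\overline{T} \geq \alpha$, the function $D$ is increasing on $[0,1]$. The addition formulas give
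\[ \overline{T} = 1 + \tfrac \alpha 2 + \tfrac \kappa 2 \cos \theta_+ \cos \theta_-, \qquad (T - T')^2 = \kappa^2 \sin^2 \theta_+ \sin^2 \theta_-. \]
Substituting these and using $\frac 14 \kappa^2 = 1 - \alpha + \frac 14 \alpha^2$, we get
\[ D(\sin^2 \theta_-) = \tfrac 14 \sin^2 \theta_- \, (\kappa \cos \theta_+ + \alpha \cos \theta_-)^2 \geq 0. \]
The claim now follows from \eqref{eq:angles}.
\end{proof}

Together, \eqref{eq:N.first} and \eqref{eq:N.second} give
\[ (m+N)^2 - (m+T)(m+T') = N^2 - TT' + 2m (N - \overline{T}) \geq (1 - n\alpha) \sin^2 \theta \geq 0. \]
Take $s \triangleq \sqrt{m + T'}$ and $t \triangleq \sqrt{m+T}$, so that $st \leq m + N$. The left side of \eqref{eq:planes} equals
\[ s^2 (m+T) + t^2 (m+T') - 2st(m+N) = 2st \, \big( st - (m+N) \big) \leq 0. \qedhere \]
\end{proof}

\begin{rema} \label{rema:equal.weights}
If $e \in P$ and $P' = e^\perp$, then $T = \alpha$, $T' = 2$, and $N = 1$. With $s = t = 1$, the smallest possible value of the sum in \eqref{eq:planes} is then $\alpha > 0$. So unequal weights are necessary.
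\end{rema}

\subsection{Embedded minimal hypersurfaces}

\begin{proof}[Proof of Theorem \ref{theo:max.principle}]
The last assertion is proved in Appendix \ref{app:sharp}. Suppose that the first one fails, so that $u(x) - u(y) - L|x-y|^\alpha$ is positive somewhere. For $\delta > 0$, consider
\begin{equation} \label{eq:doubling}
Z(x,y) \triangleq u(x) - u(y) - L |x-y|^\alpha + \delta (|x|^2 + |y|^2)
\end{equation}
on $\Sigma \times \Sigma$. We have $Z \leq C\delta$ when $x = y$ or when one of the points is on $\partial \Sigma$. So for small $\delta$, the maximum of $Z$ is attained at a pair of interior points $x \neq y$. Because $\Sigma$ is embedded, $r \triangleq |x-y| > 0$.

Apply Lemma \ref{lemm:planes} with $e = (x-y)/r$, $P = T_x \Sigma$, and $P' = T_y \Sigma$. Let $x_i(\tau)$ and $y_i(\tau)$ be the geodesics of $\Sigma$ starting at $x$ and $y$ with velocities $s v_i$ and $t w_i$. Minimality says that $\sum_i x_i''(0) = \sum_i y_i''(0) = 0$ in $\RR^{n+1}$. Therefore
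\begin{multline} \label{eq:second.derivative}
0 \geq \sum_{i=1}^n \frac{d^2}{d\tau^2} \Big|_{\tau = 0} Z(x_i(\tau), y_i(\tau)) \\
= s^2 \Delta_\Sigma u(x) - t^2 \Delta_\Sigma u(y) - L \alpha r^{\alpha - 2} \sum_{i=1}^n S(s v_i - t w_i) + 2n\delta (s^2 + t^2).
\end{multline}
The right side is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:embedded}]
By the convex hull property, $\Sigma \subset \overline{B}_1$. Fix $y \in \partial \Sigma$ and $\lambda > 0$. For $x \in \partial \Sigma$ we have $|x-y|^2 = 2(1 - x \cdot y)$, and so
\[ |u(x) - u(y)| \leq |x-y| \leq \tfrac 12 \lambda + \lambda^{-1} (1 - x \cdot y). \]
The right side is an affine function of $x$, hence harmonic. By the maximum principle, it bounds $|u(x) - u(y)|$ for all $x \in \Sigma$. We optimize in $\lambda$ and use $1 - x \cdot y \leq |x-y| \leq 2$ to get
\[ |u(x) - u(y)| \leq 2 \big( \tfrac 12 |x-y| \big)^{1/2} \leq 2 |x-y|^{1/n}. \]
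Now apply Theorem \ref{theo:max.principle}.
\end{proof}

\subsection{Degenerate elliptic equations}

The argument above never used the fact that the planes $T_x \Sigma$ fit together to form a hypersurface. We may even average them. Consider the convex cone of symmetric matrices
\[ \cA \triangleq \{ A : n A \leq (\tr A) I \}. \]
It contains the identity and all projections onto hyperplanes.

\begin{prop} \label{prop:pde}
Let $h \in C^2(B_1) \cap C^0(\overline{B}_1)$, and suppose that $h|_{\partial B_1}$ is $1$-Lipschitz. Suppose that for each $x \in B_1$ there is $A(x) \in \cA$ with $\tr A(x) > 0$ and $A(x) : \nabla^2 h(x) = 0$. Then
\[ |h(x) - h(y)| \leq 2 |x-y|^{1/n} \text{ for all } x, y \in \overline{B}_1. \]
\end{prop}

\begin{proof}
Normalize $\tr A(x) = n$. Then $I - A(x)$ is nonnegative and has trace one. Diagonalizing it shows that $A(x)$ is a convex combination of projections onto hyperplanes. So at each point there are hyperplanes $P_\pm$ with
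\begin{equation} \label{eq:two.planes}
P_+ : \nabla^2 h \geq 0 \geq P_- : \nabla^2 h.
\end{equation}
In particular, if $\ell$ is affine and $\delta > 0$, the functions $\pm h - \ell + \delta |x|^2$ have no interior maximum. Thus $h$ can be compared with affine functions. As in the proof of Corollary \ref{coro:embedded}, the estimate follows when $y \in \partial B_1$.

Suppose that it fails for some other pair. Define $Z$ on $\overline{B}_1 \times \overline{B}_1$ by \eqref{eq:doubling}, with $u = h$, $L = 2$, $\alpha = \frac 1n$. For small $\delta$ it has a maximum at interior points $x \neq y$. Apply Lemma \ref{lemm:planes} to $P = P_+(x)$ and $P' = P_-(y)$, and differentiate along the lines $(x + \tau s v_i, y + \tau t w_i)$. We obtain \eqref{eq:second.derivative} with its first two terms replaced by
\[ s^2 \, P : \nabla^2 h(x) - t^2 \, P' : \nabla^2 h(y). \]
This is nonnegative by \eqref{eq:two.planes}, so we reach the same contradiction.
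\end{proof}

\section{Harmonic functions on stationary varifolds} \label{sec:varifolds}

In this section we replace $V$ by a smooth field of matrices with values in $\cA$. Stationarity makes this field divergence free. The resulting equation is therefore in divergence form and in nondivergence form at once. The first form gives energy bounds, and the second allows us to apply Proposition \ref{prop:pde}.

\subsection{The Dirichlet problem}

\begin{proof}[Proof of Theorem \ref{theo:dirichlet}]
After rescaling, we may assume $\rho = 1$ and $\Lip(\varphi) = 1$. Let $\eta_\eps \geq 0$ be an even mollifier supported in $B_\eps$. For small $\eps$, define on a neighborhood of $\overline{B}_1$
\[ A_\eps(y) \triangleq \eps I + \int \eta_\eps(y - x) P(x) \, d\mu(x). \]
This field is smooth and positive definite, and it takes values in $\cA$. As $\eps \to 0$, the measures $A_\eps \, dy$ converge weakly to $P \mu$ in $B_1$. Applying \eqref{eq:parts} with $f = 1$ and $X = \eta_\eps(y - \cdot) \, v$, for constant vectors $v$, shows that $\divg A_\eps = 0$.

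By \cite[Theorems 6.13, 6.17]{GT}, there is $h_\eps \in C^\infty(B_1) \cap C^0(\overline{B}_1)$ with
\[ \divg (A_\eps \nabla h_\eps) = A_\eps : \nabla^2 h_\eps = 0 \text{ in } B_1, \qquad h_\eps = \varphi \text{ on } \partial B_1. \]
By Proposition \ref{prop:pde}, each $h_\eps$ satisfies \eqref{eq:holder}. Along a sequence $\eps \to 0$, they converge uniformly to a function $h$ that satisfies \eqref{eq:holder} and equals $\varphi$ on $\partial B_1$.

For $\psi \in C^\infty_c(B_1)$, two integrations by parts give $\int h_\eps \, A_\eps : \nabla^2 \psi \, dy = 0$. In the limit,
\[ \int h \, \Delta_V \psi \, d\mu = 0. \]

It remains to show that $h \in H^1_{\loc}(V)$ in $B_1$. Fix $r < 1$, and let $\zeta \in C^\infty_c(B_1)$ equal $1$ on a neighborhood of $\overline{B}_r$. Caccioppoli's inequality gives
\[ \int \zeta^2 A_\eps(\nabla h_\eps, \nabla h_\eps) \, dy \leq 4 \int h_\eps^2 \, A_\eps(\nabla \zeta, \nabla \zeta) \, dy \leq C, \]
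with $C$ independent of $\eps$. The smooth functions $g_\eps \triangleq \eta_\eps * (\zeta h_\eps)$ converge to $h$ uniformly on $B_r$. For small $\eps$, Jensen's inequality and Fubini's theorem show that
\begin{align*}
\int_{B_r} |\nabla^V g_\eps|^2 \, d\mu & \leq \int_{B_r} \int \eta_\eps(y-x) \, |P(x) \nabla h_\eps(y)|^2 \, dy \, d\mu(x) \\
& \leq \int \zeta^2 A_\eps(\nabla h_\eps, \nabla h_\eps) \, dy \leq C.
\end{align*}
Since $r < 1$ was arbitrary, $h \in H^1_{\loc}(V)$ in $B_1$.
\end{proof}

\subsection{Interior continuity}

\begin{proof}[Proof of Theorem \ref{theo:continuity}]
Suppose that $B_1 \subset U$, fix a Lipschitz function $\varphi$, and set
\[ F(r) \triangleq \int_{B_r} |u - \varphi| \, d\mu. \]
We may assume $F(1) < \infty$. Both $F$ and $r \mapsto \mu(B_r)$ are monotone. So there is $\rho \in (\frac 34, 1)$ at which both are differentiable and $F'(\rho) \leq 4 F(1)$. Let $h$ be given by Theorem \ref{theo:dirichlet} on $\overline{B}_\rho$, with boundary values $\varphi$.

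\begin{clai}
We have $\int_{B_\rho} |u - h| \, d\mu \leq \frac 4n F(1)$.
\end{clai}
\begin{proof}[Proof of claim]
By Lemma \ref{lemm:mean.value}, $r^{-n} \int_{B_r} |u-h| \, d\mu$ is nondecreasing on $(0, \rho]$. Hence, for small $\tau > 0$,
\begin{align*}
\frac{n\tau}{\rho} \int_{B_{\rho - \tau}} |u-h| \, d\mu & \leq \int_{B_\rho \setminus B_{\rho - \tau}} |u-h| \, d\mu \\
& \leq F(\rho) - F(\rho - \tau) + \mu(B_\rho \setminus B_{\rho - \tau}) \sup_{B_\rho \setminus B_{\rho - \tau}} |h - \varphi|.
\end{align*}
The last term is $o(\tau)$, since $h - \varphi$ is continuous and vanishes on $\partial B_\rho$. Divide by $\tau$ and let $\tau \to 0$.
\end{proof}

Applying \eqref{eq:mean.value} to $|u-h|$ on balls of radius $\frac 14$, we conclude that
\begin{equation} \label{eq:uniform.approximation}
|u - h| \leq C(n) \int_{B_1} |u - \varphi| \, d\mu \quad \mu\text{-a.e.\ in } B_{1/2}.
\end{equation}

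Continuity is a local statement, so in proving it we may translate and rescale to have $\overline{B}_1 \subset U$. Then there are Lipschitz functions $\varphi_k \to u$ in $L^1(B_1, \mu)$. By \eqref{eq:uniform.approximation}, the corresponding continuous functions $h_k$ converge to $u$ in $L^\infty(B_{1/2}, \mu)$. They are therefore uniformly Cauchy on $\spt V \cap B_{1/2}$, and their limit is a continuous representative of $u$.

Finally, \eqref{eq:interior} follows from \eqref{eq:uniform.approximation} and \eqref{eq:holder}.
\end{proof}

\begin{coro} \label{coro:comparison}
Let $u$ be harmonic on $V$, and let $\rho$, $\varphi$, $h$ be as in Theorem \ref{theo:dirichlet}. If $u \geq \varphi$ on $\spt V \cap \partial B_\rho$, then $u \geq h$ on $\spt V \cap \overline{B}_\rho$. In particular, if $u = \varphi$ on $\spt V \cap \partial B_\rho$, then $u$ satisfies \eqref{eq:holder} on $\spt V \cap \overline{B}_\rho$.
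\end{coro}

\begin{proof}
Let $\delta > 0$ and $w \triangleq (h - u - \delta)_+$. By continuity, $w$ vanishes on $\spt V$ near $\partial B_\rho$. So $\int_{B_r} w \, d\mu$ is constant for $r$ close to $\rho$, while $r^{-n} \int_{B_r} w \, d\mu$ is nondecreasing by Lemma \ref{lemm:mean.value}. This forces $w = 0$. For the second assertion, apply the first to $\pm u$ and $\pm h$.
\end{proof}

\section{Positive harmonic functions} \label{sec:positive}

\subsection{Sets of small measure}

We first show that a nonnegative harmonic function cannot concentrate on a small set. The estimate is uniform in $V$, which will matter in Section \ref{sec:infinity}.

\begin{lemm} \label{lemm:small.sets}
For each $\Lambda$ there is $\delta = \delta(n, \Lambda) > 0$ with the following property. Suppose that $B_3 \subset U$ and $\mu(B_3) \leq \Lambda$. If $E \subset B_1$ is a Borel set with $\mu(E) \leq \delta$, and $u \geq 0$ is harmonic on $V$, then
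\[ \sup_{\spt V \cap B_{1/4}} u \leq C(n) \int_{B_1 \setminus E} u \, d\mu. \]
\end{lemm}

\begin{proof}
For $s > 0$, the function
\[ k_s(z) \triangleq \int_{|z|}^2 t \, (t^2 + s^2)^{-n/2} \, dt \]
is smooth on $\RR^{n+1}$ and nonnegative on $\overline{B}_2$. For every hyperplane $P$,
\[ - P : \nabla^2 k_s(z) = \frac{n (s^2 + |z|^2 - |Pz|^2)}{(|z|^2 + s^2)^{1 + n/2}} \geq s^{-n} f(|z|/s), \qquad f(t) \triangleq \frac{n}{(1+t^2)^{1 + n/2}}. \]
Let $c \triangleq \int_{\RR^n} f(|z|) \, dz$, and set
\[ w_s(x) \triangleq \frac 1c \int_E k_s(x-y) \, d\mu(y), \qquad a_s(x) \triangleq \min \Big\{ 1, \frac{1}{c s^n} \int_E f \Big( \frac{|x-y|}{s} \Big) \, d\mu(y) \Big\}. \]
Then $-\Delta_V w_s \geq a_s \geq 0$. At $\mu$-a.e.\ point of $E$, the restriction of $\mu$ to $E$ has $n$-dimensional density at least one. Since $f$ is decreasing, the layer cake formula and Fatou's lemma show that $a_s \to 1$ at such points as $s \to 0$.

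For $x \in B_1$, the monotonicity formula gives
\[ 0 \leq c \, w_s(x) \leq \int_0^2 t^{1-n} \mu(E \cap B_t(x)) \, dt \leq \int_0^2 t^{1-n} \min \{ \Lambda t^n, \delta \} \, dt. \]
We can therefore fix $\delta$ so that $4n w_s \leq \frac 14$ on $B_1$ for all $s$. The function $\psi_s \triangleq 1 - |x|^2 - 4n w_s$ satisfies
\[ \Delta_V \psi_s \geq 2n (2 a_s - 1), \qquad \psi_s \leq 1 - |x|^2 \text{ on } B_1, \qquad \psi_s \geq \tfrac 12 \text{ on } B_{1/2}. \]
Let $\Phi$ be smooth and convex, with $\Phi = 0$ on $(-\infty, \frac 14]$ and $\Phi' = 1$ on $[\frac 12, \infty)$. Then $\Phi(\psi_s)|_{B_1} \in C^\infty_c(B_1)$, so
\begin{align*}
0 = \frac{1}{2n} \int_{B_1} u \, \Delta_V \Phi(\psi_s) \, d\mu & \geq \int_{B_1} u \, \Phi'(\psi_s) (2a_s - 1) \, d\mu \\
& \geq \int_{E \cap B_{1/2}} u \, d\mu - 2 \int_E u \, (1 - a_s) \, d\mu - \int_{B_1 \setminus E} u \, d\mu.
\end{align*}
The middle term tends to zero with $s$. Hence $\int_{B_{1/2}} u \, d\mu \leq 2 \int_{B_1 \setminus E} u \, d\mu$, and \eqref{eq:mean.value} finishes the proof.
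\end{proof}

\subsection{The Harnack inequality}

Connectedness enters only through the following consequence of Theorem \ref{theo:continuity}.

\begin{lemm} \label{lemm:constancy}
If $\spt V$ is connected, $g \in H^1_{\loc}(V)$, and $\nabla^V g = 0$, then $g$ is constant.
\end{lemm}

\begin{proof}
For each $t$, the indicator function of $\{ g > t \}$ is a bounded pointwise limit of Lipschitz functions of $g$. So it lies in $H^1_{\loc}(V)$ and has zero gradient. It is thus harmonic. Its continuous representative takes only the values $0$ and $1$, and must be constant. Hence each set $\{ g > t \}$ is either null or of full measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:harnack}]
By considering $u + \eps$, it is enough to treat functions with positive infimum. Suppose that $u_k$ are such harmonic functions and that
\begin{equation} \label{eq:harnack.fails}
\inf_K u_k \big/ \sup_K u_k \to 0.
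\end{equation}

Choose finitely many balls with $B_{3r_j}(x_j) \subset\subset U$ such that $W' \triangleq \bigcup_j B_{r_j/4}(x_j)$ contains $K$. Let $W \triangleq \bigcup_j B_{r_j}(x_j)$. By Lemma \ref{lemm:small.sets}, there are $\delta \in (0, \mu(W))$ and $C$ such that every nonnegative harmonic function $v$ with $\mu(W \cap \{ v > 1 \}) \leq \delta$ satisfies $v \leq C$ on $\spt V \cap W'$. Multiply each $u_k$ by a positive constant so that
\begin{equation} \label{eq:quantile}
\mu(W \cap \{ u_k > 1 \}) \leq \delta \leq \mu(W \cap \{ u_k \geq 1 \}).
\end{equation}
Then $u_k \leq C$ on $\spt V \cap W'$.

By Caccioppoli's inequality, a subsequence converges weakly in $L^2(W', \mu)$ to a function $u \geq 0$ that is harmonic in $W'$. By \eqref{eq:mean.value}, evaluation at a point of $\spt V \cap W'$ is a bounded linear functional on harmonic functions in $L^2(W', \mu)$. So $u_k \to u$ pointwise, and hence in $L^1(W', \mu)$. Another application of \eqref{eq:mean.value} shows that the convergence is locally uniform on $\spt V \cap W'$.

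\begin{clai}
We have $u > 0$ almost everywhere in $W'$.
\end{clai}
\begin{proof}[Proof of claim]
Otherwise, $u$ vanishes on a compact set $Y \subset \spt V \cap W'$ of positive measure. Then $M_k \triangleq (\sup_Y u_k)^{-1} \to \infty$. Testing the equation for $u_k$ with $\zeta^2 / u_k$ gives the usual logarithmic estimate
\[ \int \zeta^2 |\nabla^V \log u_k|^2 \, d\mu \leq 4 \int |\nabla^V \zeta|^2 \, d\mu, \qquad \zeta \in C^\infty_c(U). \]
It follows that the functions
\[ g_k \triangleq \min \Big\{ 1, \frac{(-\log u_k)_+}{\log M_k} \Big\} \]
have gradients tending to zero in $L^2_{\loc}(\mu)$ on all of $U$. By Lemma \ref{lemm:constancy}, a subsequence converges weakly to a constant. This constant is $1$, because $g_k = 1$ on $Y$. But \eqref{eq:quantile} gives $\int_W g_k \, d\mu \leq \mu(W) - \delta$, a contradiction.
\end{proof}

Now let $x \in \spt V$ and $B_r(x) \subset W'$. For $t > 0$, \eqref{eq:mean.value} gives
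\[ (1 - u(x)/t)_+ \leq \frac{\mu(B_r(x) \cap \{ u < t \})}{\omega_n r^n}. \]
By the claim, the right side tends to zero with $t$, so $u(x) > 0$. Thus $u_k$ converges uniformly on $K$ to a positive continuous function. This contradicts \eqref{eq:harnack.fails}.
\end{proof}

\section{Harmonic functions at infinity} \label{sec:infinity}

Let $V$ and $\bC$ be as in Theorem \ref{theo:liouville}. There are $R_i \to \infty$ such that the images $V_i$ of $V$ under $x \mapsto x/R_i$ converge to $\bC$ as varifolds. We write $\mu_i$ for their weight measures. The limit is a stationary integral cone (see \cite[\S 19, \S 42]{Simon:GMT}). That is, the radial direction is tangent to $\bC$ almost everywhere, and its weight measure has the form $r^{n-1} \, dr \, d\lambda(\vartheta)$ in polar coordinates, for a finite measure $\lambda$ on $\partial B_1$.

\subsection{Equidistribution of harmonic measure}

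The next proposition says that harmonic measure on large spheres, seen from \emph{any} fixed point of $V$, approaches the normalized measure on the link of $\bC$.

\begin{prop} \label{prop:equidistribution}
Fix $\rho > 0$ and a Lipschitz function $\varphi$ on $\partial B_\rho$. Let $h_i$ be given by Theorem \ref{theo:dirichlet} for $V_i$. If $x_i \to 0$, then
\[ \lim_{i \to \infty} h_i(x_i) = \frac{1}{\lambda(\partial B_1)} \int \varphi(\rho \vartheta) \, d\lambda(\vartheta). \]
\end{prop}

\begin{proof}
By \eqref{eq:holder}, any subsequence of the $h_i$ has a further subsequence converging uniformly on $\overline{B}_\rho$ to some $h$. It suffices to identify $h(0)$. Varifold convergence gives
\[ \int h \, \Delta_{\bC} \psi \, d\Vert \bC \Vert = 0 \text{ for all } \psi \in C^\infty_c(B_\rho). \]
Given $\gamma \in C^\infty_c((0, \rho))$, take $\psi(x) = -\int_{|x|}^\rho t^{1-n} \gamma(t) \, dt$. Since the radial direction is tangent to $\bC$, we have $\Delta_{\bC} \psi = r^{1-n} \gamma'(r)$. Thus the continuous function $m(r) \triangleq \int h(r\vartheta) \, d\lambda(\vartheta)$ satisfies $\int_0^\rho m \gamma' \, dr = 0$ for all $\gamma$. It is therefore constant on $[0, \rho]$, and $m(0) = m(\rho)$ is the desired identity.
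\end{proof}

\subsection{Liouville theorems}

\begin{proof}[Proof of Theorem \ref{theo:liouville}]
Let $\cR$ be the set of points $p \neq 0$ at which $\bC$ has density one. It is nonempty in both cases: if the density at the origin is one, then $\bC$ is a hyperplane.

Let $p \in \cR$. By Allard's regularity theorem \cite{Allard}, near $p$ the $V_i$ are smooth graphs of multiplicity one for large $i$, and they converge smoothly to $\bC$. The classical Harnack inequality on these graphs provides $\sigma_p > 0$ and $C_p$ such that
\begin{equation} \label{eq:patch}
\sup_{\spt V_i \cap B_{\sigma_p}(p)} v \leq C_p \inf_{\spt V_i \cap B_{\sigma_p}(p)} v
\end{equation}
for all large $i$ and all nonnegative harmonic functions $v$ on $V_i$. The sets appearing here are nonempty.

\begin{clai}
Let $u$ be harmonic on $V$ with $\inf u = 0$, and let $u_i(x) \triangleq u(R_i x)$. For each $p \in \cR$,
\[ \lim_{i \to \infty} \; \sup_{\spt V_i \cap B_{\sigma_p}(p)} u_i = 0. \]
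\end{clai}
\begin{proof}[Proof of claim]
Let $m_i$ be the infimum of $u_i$ on $\spt V_i \cap B_{\sigma_p}(p)$. Apply Proposition \ref{prop:equidistribution} with $\rho = |p|$ and $\varphi(x) = (1 - |x-p|/\sigma_p)_+$. The limit $c_p$ in that proposition is positive, because $p/\rho \in \spt \lambda$.

We have $u_i \geq m_i \varphi$ on $\spt V_i \cap \partial B_\rho$. For any fixed $x_0 \in \spt V$ and large $i$, Corollary \ref{coro:comparison} gives
\[ u(x_0) = u_i(x_0/R_i) \geq m_i h_i(x_0/R_i). \]
Hence $\limsup_i m_i \leq u(x_0)/c_p$. The constant $c_p$ does not depend on $x_0$, and $\inf u = 0$. So $m_i \to 0$, and the claim follows from \eqref{eq:patch}.
\end{proof}

To prove (1), let $u$ be bounded and harmonic. Apply the claim to $u - \inf u$ and to $\sup u - u$, at the same point $p$. The sum of these two functions is the constant $\sup u - \inf u$, which must therefore vanish.

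To prove (2), we may assume $\inf u = 0$. Let $\delta$ be given by Lemma \ref{lemm:small.sets} for $\Lambda = \sup_i \mu_i(B_3)$. Since $\cR$ has full measure in $\bC$, there is a finite union $W$ of balls $B_{\sigma_p}(p)$, $p \in \cR$, with $\Vert \bC \Vert(\overline{B}_1 \setminus W) < \delta$. The set $\overline{B}_1 \setminus W$ is compact, so $\mu_i(B_1 \setminus W) < \delta$ for large $i$. For any $x_0 \in \spt V$, Lemma \ref{lemm:small.sets} and the claim now give
\[ u(x_0) = u_i(x_0/R_i) \leq C(n) \int_{B_1 \cap W} u_i \, d\mu_i \to 0. \]
Thus $u \equiv 0$.
\end{proof}

\appendix

\section{The mean value inequality} \label{app:mean.value}

The following is due to Michael--Simon \cite{MS}; see also \cite[\S 17]{Simon:GMT}. We include the proof for our class of functions. It does not use Theorem \ref{theo:continuity}.

\begin{lemm} \label{lemm:mean.value}
Let $u$ be harmonic on $V$, let $\Phi : \RR \to [0, \infty)$ be convex and Lipschitz, and set $w \triangleq \Phi(u)$. Then $r^{-n} \int_{B_r(x)} w \, d\mu$ is nondecreasing in $r$ as long as $B_r(x) \subset U$. Moreover, for such $r$,
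\begin{equation} \label{eq:mean.value}
w(x) \leq \frac{1}{\omega_n r^n} \int_{B_r(x)} w \, d\mu
\end{equation}
at $\mu$-a.e.\ $x$, and at every $x \in \spt V$ if $w$ is continuous.
\end{lemm}

\begin{proof}
Let $0 \leq \psi \in C^\infty_c(U)$. If $\Phi$ is smooth and $\Phi''$ is bounded, testing the equation with $\Phi'(u) \psi$ gives
\[ \int w \, \Delta_V \psi \, d\mu = \int \Phi''(u) |\nabla^V u|^2 \psi \, d\mu \geq 0. \]
By mollifying $\Phi$, we get $\int w \, \Delta_V \psi \, d\mu \geq 0$ in general.

Take $x = 0$. Let $\gamma$ be smooth and nonincreasing, with $\gamma = 1$ near $0$ and $\gamma = 0$ on a neighborhood of $[1, \infty)$. The function $\psi(y) = \int_{|y|}^\infty t \, \gamma(t/r) \, dt$ satisfies
\[ \Delta_V \psi \leq - n \gamma(|y|/r) - (|y|/r) \, \gamma'(|y|/r). \]
So $J(r) \triangleq \int w \, \gamma(|y|/r) \, d\mu$ satisfies $r J' \geq n J$. Letting $\gamma$ increase to the indicator function of $[0,1)$ proves the monotonicity. Then \eqref{eq:mean.value} holds at every Lebesgue point of $w$, because $V$ has density at least one on its support.
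\end{proof}

\section{Sharpness of the exponent} \label{app:sharp}

Fix $\alpha \in (\frac 1n, 1)$. We construct a counterexample to the conclusion of Theorem \ref{theo:max.principle} from two small perpendicular disks. Since $\frac{1-\alpha}{n-1} < \frac 1n$, we can choose $p, q > 0$ with
\begin{equation} \label{eq:pq}
q < \frac{1}{n-1}, \qquad \frac{1-\alpha}{n-1} < p < \frac{q}{1+q}.
\end{equation}
In $\RR^{n-1} \times \RR \times \RR$, let $\Sigma \triangleq D \cup D'$, where
\[ D \triangleq \{ x = (x', 1 + \xi, 0) : |x'|^2 + \xi^2 \leq \delta^2 \}, \qquad D' \triangleq \{ y = (y', 0, \eta) : |y'|^2 + \eta^2 \leq \delta^2 \}. \]
Define a harmonic function on $\Sigma$ by
\begin{align*}
u(x) & \triangleq 1 + \alpha \xi + \tfrac \alpha 2 p \, \big( |x'|^2 - (n-1) \xi^2 \big) \text{ on } D, \\
u(y) & \triangleq \tfrac \alpha 2 q \, \big( |y'|^2 - (n-1) \eta^2 \big) \text{ on } D'.
\end{align*}
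For $x \in D$ and $y \in D'$, Taylor expansion shows that $\frac 2\alpha \big( |x-y|^\alpha - u(x) + u(y) \big)$ equals
\[ \big( (n-1) p - (1-\alpha) \big) \xi^2 + \big( 1 - (n-1) q \big) \eta^2 + |x' - y'|^2 + q |y'|^2 - p |x'|^2, \]
up to terms of third order. This quadratic form is positive definite by \eqref{eq:pq}.

So for small $\delta$ we have $0 < u(x) - u(y) \leq |x-y|^\alpha$ on $D \times D'$, with equality only at the pair of centers. For two points in the same disk, the H\"older quotient is $O(\delta^{1-\alpha})$. The hypothesis of Theorem \ref{theo:max.principle} therefore holds with some $L < 1$, while the conclusion fails at the centers.

\begin{thebibliography}{MPR06}

\bibitem[All72]{Allard}
William K. Allard.
\newblock On the first variation of a varifold.
\newblock {\em Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem[BDD25]{BDD}
Camillo Brena, Stefano Decio, and Camillo De Lellis.
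\newblock Remarks and conjectures on stationary varifolds.
\newblock arXiv:2503.00651, 2025.

\bibitem[BG72]{BG}
Enrico Bombieri and Enrico Giusti.
\newblock Harnack's inequality for elliptic differential equations on minimal surfaces.
\newblock {\em Invent. Math.}, 15:24--46, 1972.

\bibitem[CM98]{CM}
Tobias H. Colding and William P. Minicozzi II.
\newblock Liouville theorems for harmonic sections and applications.
\newblock {\em Comm. Pure Appl. Math.}, 51(2):113--138, 1998.

\bibitem[Cor56]{Cordes}
Heinz Otto Cordes.
\newblock \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen.
\newblock {\em Math. Ann.}, 131:278--312, 1956.

\bibitem[GT01]{GT}
David Gilbarg and Neil S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Springer-Verlag, Berlin, 2001.

\bibitem[IL90]{IL}
Hitoshi Ishii and Pierre-Louis Lions.
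\newblock Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.
\newblock {\em J. Differential Equations}, 83(1):26--78, 1990.

\bibitem[Ilm96]{Ilmanen}
Tom Ilmanen.
\newblock A strong maximum principle for singular minimal hypersurfaces.
\newblock {\em Calc. Var. Partial Differential Equations}, 4(5):443--467, 1996.

\bibitem[LR86]{LR}
Torgny Lindvall and L. C. G. Rogers.
\newblock Coupling of multidimensional diffusions by reflection.
\newblock {\em Ann. Probab.}, 14(3):860--872, 1986.

\bibitem[Men16]{Menne}
Ulrich Menne.
\newblock Sobolev functions on varifolds.
\newblock {\em Proc. Lond. Math. Soc. (3)}, 113(6):725--774, 2016.

\bibitem[MPR06]{MPR}
William H. Meeks III, Joaqu\'in P\'erez, and Antonio Ros.
\newblock Liouville-type properties for embedded minimal surfaces.
\newblock {\em Comm. Anal. Geom.}, 14(4):703--723, 2006.

\bibitem[MS73]{MS}
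James H. Michael and Leon M. Simon.
\newblock Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$.
\newblock {\em Comm. Pure Appl. Math.}, 26:361--379, 1973.

\bibitem[Nee09]{Neel}
Robert W. Neel.
\newblock A martingale approach to minimal surfaces.
\newblock {\em J. Funct. Anal.}, 256(8):2440--2472, 2009.

\bibitem[Sim83]{Simon:GMT}
Leon Simon.
\newblock {\em Lectures on geometric measure theory}.
\newblock Centre for Mathematical Analysis, Australian National University, Canberra, 1983.

\bibitem[Sim87]{Simon:strict}
Leon Simon.
\newblock A strict maximum principle for area minimizing hypersurfaces.
\newblock {\em J. Differential Geom.}, 26(2):327--335, 1987.

\bibitem[Wic14]{Wick}
Neshan Wickramasekera.
\newblock A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces.
\newblock {\em Calc. Var. Partial Differential Equations}, 51:799--812, 2014.

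\end{thebibliography}

\end{document}
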